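# Stackelberg shortest-path pricing is hard to approximate: a short proof without PCPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Briest and Khanna proved that Stackelberg shortest-path pricing is quasi-NP-hard to approximate within $2-o(1)$, using the PCP theorem and parallel repetition. We give a short direct reduction from 3SAT showing that even factor $2$ is NP-hard. Its soundness proof is one local inequality, summed along the customer's path. A small modification gives NP-hardness within $(\frac12-\varepsilon)\log_2 m$, where $m$ is the number of priceable arcs. This matches the algorithm of Roch, Savard and Marcotte, including the leading constant.

## 1. Introduction

An instance of **StackSP** is a directed graph with nodes $s$ and $t$. Some arcs have fixed nonnegative costs, and the other $m$ arcs are *priceable*. We choose a nonnegative price for each priceable arc, and a customer then buys a cheapest $s$–$t$ path. Our *revenue* is the sum of the prices on this path, and OPT is the best achievable revenue. Ties are conventionally broken in our favour, but the revenue bounds below hold under every tie-breaking rule. Logarithms are to base 2.

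### Previous results

Roch, Savard and Marcotte [5] proved that StackSP is strongly NP-hard and gave a $(\frac12\log m+1)$-approximation algorithm. Joret [4] proved APX-hardness. The theorem that we reprove is the following.

> **Theorem (Briest and Khanna [1]).** For any $\varepsilon>0$, StackSP cannot be approximated in polynomial time within $2-2^{-\Omega(\log^{1-\varepsilon}m)}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.

Independently, Chalermsook, Laekhanukit and Nanongkai [3] proved NP-hardness within $2-\varepsilon$ for every fixed $\varepsilon>0$. The two groups published the $2-o(1)$ bound jointly in [2]. I know of no stronger bound in the literature, and of no earlier proof of even APX-hardness that avoids the PCP theorem.

The proofs in [1] and [3] start from Label Cover, so they rest on both the PCP theorem and Raz's parallel repetition theorem. They then decode a good labelling from a profitable path. For this, [1] groups the gadgets into "islands" and accounts for the shortcuts that enter and leave gadgets. The proof in [3] reorders the constraints and establishes a path decomposition theorem.

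### What is new

**Theorem 1.** It is NP-hard to approximate StackSP within a factor of $2$.

This implies the Briest–Khanna theorem at full strength. An algorithm with their ratio is a 2-approximation, so it would give $\mathrm{NP}=\mathrm{P}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.

Section 2 is the entire proof. The only complexity result it uses is the NP-hardness of ordinary 3SAT. It needs no PCP theorem, no parallel repetition, no islands and no decoding of an approximate solution. The reduction creates the gap itself: a single falsified clause suffices to limit the revenue at every point of the customer's path.

Section 3, which is not needed for Theorem 1, pushes the same argument to the optimal threshold.

**Theorem 2.** For every fixed $\varepsilon\in(0,\frac12)$, it is NP-hard to approximate StackSP within $(\frac12-\varepsilon)\log m$.

This answers the questions in [1] of whether super-constant hardness holds and whether a sublogarithmic approximation is possible.

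**Borrowed ideas.** Letting a priceable path choose literals, with fixed-cost shortcuts between opposite literals, is due to [5]. Shortcut costs that depend on the distance skipped appear in [4, 1, 3], where the dependence is linear. Instances whose optimum is a logarithmic factor below the natural upper bound appear in [5, 2]. The new ingredient here is a nested arrangement of copies of the whole formula, combined with shortcut costs $d\log d$. The nesting ensures that, for an unsatisfiable formula, any two consecutive shortcuts on a path can be bypassed by a single longer one.

## 2. Proof of Theorem 1

Let $\varphi$ be a 3-CNF formula and let $k\ge2$ be an integer. We build an instance in which

- $\mathrm{OPT}\le 2k$ if $\varphi$ is unsatisfiable, and
- $\mathrm{OPT}\ge k(\log k-3)$ if $\varphi$ is satisfiable.

For positive integers $d$, put $c(d)=\lceil d\log d\rceil$. In particular, $c(1)=0$. Convexity of $x\log x$ gives $(a+b)\log\frac{a+b}{2}\le a\log a+b\log b$. Hence, for positive integers $a$ and $b$,

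$$c(a+b)\le c(a)+c(b)+a+b. \tag{1}$$

### The construction

We use two kinds of *blocks*. Each is a sequence of layers of nodes, and each node is labelled by a literal.

- An *assignment block* has one layer for each variable $y$. The layer has two nodes, labelled $y$ and $\neg y$.
- A *clause block* has one layer for each clause. The layer has one node for each literal of the clause.

The graph consists of *stations* $0,1,\dots,k$. Station $0$ is the single node $x_0=s$, and station $k$ is the single node $x_k=t$. Every other station $j$ is its own copy of the sequence of layers

$$C_1,\ C_2,\ \dots,\ C_k,\ \ x_j,\ \ A_k,\ \dots,\ A_2,\ A_1 .$$

Here $C_1$, $A_1$ and the *hub* $x_j$ are single unlabelled nodes. The blocks $C_2,\dots,C_k$ are clause blocks, and $A_2,\dots,A_k$ are assignment blocks. Within a station, there is a **priceable arc** from every node to every node of the next layer.

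The fixed-cost arcs are called **links**. Every link from station $i$ to station $j>i$ costs $c(j-i)$. There are three kinds.

- *Hub links.* If $i=0$ or $j=k$, there is a link from $x_i$ to $x_j$.
- *Step links.* If $0<i<j<k$ and $j-i=1$, there is a link from $A_1$ in station $i$ to $C_1$ in station $j$.
- *Conflict links.* If $0<i<j<k$ and $d=j-i\ge2$, there is a link from each node of $A_d$ in station $i$ to each node of $C_d$ in station $j$ that carries the opposite literal.

The graph is acyclic and can be built in time polynomial in $k$ and the size of $\varphi$. Links enter a station at or before its hub and leave at or after its hub. Hence an $s$–$t$ path contains the hub of every station it visits.

Say that a path *crosses* a block if it visits every layer of that block. We use unsatisfiability only through the following observation.

> $(*)$ If $\varphi$ is unsatisfiable and a path crosses an assignment block $A$ and a clause block $C$, then it contains a node of $A$ and a node of $C$ with opposite labels.

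Indeed, the path's nodes in $A$ form a truth assignment. This assignment falsifies some clause, and the path visits a literal of that clause in $C$.

### Soundness

**Lemma 3.** If $\varphi$ is unsatisfiable, then $\mathrm{OPT}\le 2k$.

*Proof.* Fix any prices and a cheapest $s$–$t$ path $P$. Let $i<j<l$ be three stations that $P$ visits consecutively. We claim that *some link joins a node of $P$ in station $i$ to a node of $P$ in station $l$.*

If $i=0$ or $l=k$, take the hub link. Otherwise, $P$ passes through the following blocks and hubs in order, among others:

$$\underbrace{x_i\to \boxed{A_{l-i}}\to A_{j-i}}_{\text{station }i}\ \xrightarrow{\ \text{link}\ }\ \underbrace{C_{j-i}\to x_j\to A_{l-j}}_{\text{station }j}\ \xrightarrow{\ \text{link}\ }\ \underbrace{C_{l-j}\to\boxed{C_{l-i}}\to x_l}_{\text{station }l}.$$

The path crosses both boxed blocks, because $l-i$ exceeds both $j-i$ and $l-j$, and blocks of larger index lie nearer the hub. By $(*)$, it visits opposite literals in these two blocks. A conflict link joins them, which proves the claim.

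Let $\tau_j$ be the revenue from $P$ inside station $j$. Since $P$ is cheapest, its subpath between the two ends of the link costs no more than the link. Therefore

$$c(j-i)+\tau_j+c(l-j)\le c(l-i).$$

By (1), $\tau_j\le l-i$. If $P$ visits the stations $0=i_0<i_1<\dots<i_q=k$, its total revenue is thus at most

$$\sum_{r=1}^{q-1}(i_{r+1}-i_{r-1})\le 2k. \qquad\square$$

### Completeness

**Lemma 4.** If $\varphi$ is satisfiable, then $\mathrm{OPT}\ge k(\log k-3)$.

*Proof.* Fix a satisfying assignment. Choose one node in every layer, taking a true literal whenever the layer is labelled. Set prices as follows.

- For $0<j<k$, the arc from $x_j$ to the chosen node of the next layer has price $p_j=\log\min(j,k-j)$.
- All other priceable arcs between chosen nodes have price $0$.
- The remaining priceable arcs are *closed*: they have price $c(k)+1$.

The customer uses no closed arc, because the link $s\to t$ costs only $c(k)$. Nor does the customer use a conflict link, because one end of such a link is a false literal. A false node of an assignment block can be entered only by closed arcs, and a false node of a clause block can be left only by closed arcs.

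Let $Q$ be the path that takes the link $s\to x_1$, follows the chosen nodes to $x_{k-1}$ using step links between stations, and takes the link $x_{k-1}\to t$. All its links are free and $p_{k-1}=0$, so its cost and its revenue both equal $R=\sum_{j=1}^{k-1}p_j$.

Every other candidate path arises from $Q$ by replacing a prefix, a suffix, or both, with hub links $x_0\to x_d$ or $x_{k-d}\to x_k$, where $d\ge2$. The part that such a link replaces costs at most $\log1+\dots+\log d<c(d)$. So $Q$ is the unique cheapest path, and the revenue is $R$.

Finally, $\min(j,k-j)\ge j(k-j)/k$ and Stirling's bound $k!\ge\sqrt k\,(k/e)^k$ give

$$2^R\ \ge\ \frac{(k!)^2}{k^{k+1}}\ \ge\ \Big(\frac{k}{e^2}\Big)^k\ \ge\ \Big(\frac k8\Big)^k. \qquad\square$$

### Conclusion

Take $k=256$. If $\varphi$ is satisfiable, then $\mathrm{OPT}\ge5k$. Otherwise, $\mathrm{OPT}\le2k$. A 2-approximation algorithm therefore obtains revenue greater than $2k$ exactly when $\varphi$ is satisfiable. This proves Theorem 1, and with it the theorem of Briest and Khanna. $\blacksquare$

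## 3. The optimal threshold: proof of Theorem 2

Let $N$ be the number of variables plus the number of clauses of $\varphi$. The instance above has $m=O(k^2N)$ priceable arcs and gap $\frac12(\log k-3)$. Taking $k=N$ already gives hardness within $\Omega(\log m)$. To obtain the constant $\frac12$, we use fewer blocks in each station.

**The modified instance.** Let $k\ge256$ be a power of two, and put

$$\delta=\frac1{\log^2k},\qquad w_r=(1+\delta)^{r-1}-1\quad(r\ge1).$$

Thus $w_1=0$ and $w_{r+1}=w_r+\delta(1+w_r)$. Let $h$ be the least index with $w_h>c(k)$, so $h=O(\log^3k)$. Make two changes to the construction.

1. For $0<j<k$, station $j$ is now $C_1,\dots,C_h,\ x_j,\ A_h,\dots,A_1$.
2. The conflict links are replaced as follows. For all $0<i<j<k$ and all $2\le r\le h$, join each node of $A_r$ in station $i$ to each oppositely labelled node of $C_r$ in station $j$, at cost $c(j-i)+w_r$. Such a link has *level* $r$ and *surcharge* $w_r$.

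Hub links and step links are unchanged and have surcharge $0$. Step links have level $1$. All costs are rationals with polylogarithmically many bits in $k$, and $m=O(Nk\log^3k)$.

**Completeness.** The proof of Lemma 4 applies word for word. If $\varphi$ is satisfiable, then $\mathrm{OPT}\ge k(\log k-3)$.

**Soundness.** Suppose that $\varphi$ is unsatisfiable. Fix any prices and a cheapest path $P$. Since $P$ costs at most $c(k)$, its surcharges sum to at most $c(k)$. In particular, it uses no link of level $h$.

Let $i<j<l$ be consecutive stations on $P$, and let $w$ and $w'$ be the surcharges of the two links that $P$ uses between them. We show that

$$\tau_j\le l-i+\delta(1+w+w'). \tag{2}$$

If $i=0$ or $l=k$, the hub link gives $\tau_j\le l-i$ as before. Otherwise, let $r<h$ be the larger of the two links' levels, so that $w_r\le w+w'$. Then $P$ crosses $A_{r+1}$ in station $i$ and $C_{r+1}$ in station $l$. By $(*)$, a link of level $r+1$ joins two nodes of $P$ in these blocks. Comparing $P$ with this link gives

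$$c(j-i)+w+\tau_j+c(l-j)+w'\ \le\ c(l-i)+w_r+\delta(1+w_r).$$

Together with (1) and $w_r\le w+w'$, this proves (2).

Now sum (2) along $P$. Each surcharge is counted at most twice, so

$$\mathrm{OPT}\le 2k+\delta\big(k+2c(k)\big)=2k+O(k/\log k).$$

**Parameters.** Fix an integer $a\ge1/\varepsilon$, and let $k$ be the least power of two that is at least $\max(256,N^a)$. The reduction runs in polynomial time. As $N\to\infty$, we have $\log m\le(1+1/a+o(1))\log k$. The ratio of the completeness bound to the soundness bound is therefore

$$\Big(\frac12-o(1)\Big)\log k\ \ge\ \Big(\frac12-\frac\varepsilon2-o(1)\Big)\log m.$$

This exceeds $(\frac12-\varepsilon)\log m$ for all sufficiently large $N$, and smaller formulas can be decided by brute force. Hence a polynomial-time $(\frac12-\varepsilon)\log m$-approximation would decide 3SAT in polynomial time. $\blacksquare$
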